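\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\usepackage[top=3.5cm,bottom=3cm,left=2.6cm,right=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cc}{\Subset}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
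\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Forbidden Junctions]{Forbidden Junctions and the $\Gamma$-Limit of Phase-Fields for Willmore's Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which singular interfaces are limits of phase fields with bounded diffuse area and Willmore energy. It has been conjectured that the $\Gamma$-limit in the plane is the elastic energy of integral varifolds. We disprove this for the standard quartic potential: there is a set whose boundary is a multiplicity one varifold with bounded curvature and at which the $\Gamma$-limit is infinite.

The cause is an approximate conservation law which varifolds do not obey. Nearly parallel interfaces that meet at a point must leave it in nearly the directions in which they arrived, up to a permutation. We prove this by constructing an approximate Lax pair for entire solutions of the Allen--Cahn equation. It requires no stability, symmetry or bound on the multiplicity by one.

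As applications, the corner angles of every planar set with finite $\Gamma$-limit are summable to a power below one, and the compactness theorem of Hutchinson and Tonegawa has no converse. In three dimensions, we find a solid of revolution which has finite $\Gamma$-limit but cannot be approximated by axisymmetric phase fields of bounded energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Willmore's energy $\int_\Sigma |H|^2\dd\Ha^{n-1}$ of a hypersurface, known as Euler's elastica energy when $\Sigma$ is a plane curve, is often computed with diffuse interfaces. Let $\Omega\subset\R^n$ be bounded and open, $W(u)=\frac14(u^2-1)^2$ and $c_0=\int_{-1}^1\sqrt{2W}$. With $u\in W^{2,2}_{loc}(\Omega)$ we associate $f_\eps=-\eps\Delta u+\eps^{-1}W'(u)$, the measures
\[
\mu_\eps=\frac1{c_0}\Big(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big)\dd X,\qquad
\alpha_\eps=\frac1{c_0\eps}\,f_\eps^2\dd X,
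\]
and the energy $\E_\eps(u)=\mu_\eps(\Omega)+\alpha_\eps(\Omega)$. For a set $E$, let $u_E=\chi_E-\chi_{\Omega\setminus E}$. We write $\E^-(E)$ and $\E^+(E)$ for the lower and upper $\Gamma(L^1(\Omega))$-limits of $\E_\eps$ at $u_E$.

If $\partial E$ is smooth, both limits equal $\int_{\partial E}1+|H|^2\dd\Ha^{n-1}$. The upper bound is due to Bellettini and Paolini \cite{BP}. The lower bound was proved by R\"oger and Sch\"atzle \cite{RS} for $n=2,3$ (see also \cite{NT}), and recently by Freguglia and Inversi \cite{FI} in all dimensions. Dondl and Wojtowytsch \cite{DW} described how phase fields of bounded energy converge away from the interface, and how their level sets approach it.

In all these works, the limit of $\mu_\eps$ is an integral varifold with square integrable mean curvature. Which varifolds actually occur is much less clear. This matters because limits of minimisers need not be smooth, and singular interfaces are commonly seen in simulations \cite{ERR,BMO}. Saddle solutions of the Allen--Cahn equation \cite{DFP} let plane curves cross at no cost. The $\Gamma$-limit is therefore not the relaxation of the elastica energy from smooth sets, which is infinite at crossings \cite{BDP,Mu}.

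R\"atz and R\"oger \cite{RR} list the description of the $\Gamma$-limit and of its domain as open problems. They record the conjecture, attributed to \cite{BMO}, that it is given by the extension of the energy to integral varifolds. We take this to mean the functional
\[
\V(E)=\inf\Big\{\int 1+|H_\mu|^2\dd\mu\Big\},
\]
where $\mu$ ranges over the integral varifolds in $\Omega$ with $H_\mu\in L^2(\mu)$ whose multiplicity is almost everywhere odd on $\partial^*E$ and even elsewhere. Asking only that $\mu\ge \Ha^{n-1}|_{\partial^*E}$ gives a smaller functional, so the counterexamples below apply to that version too.

We need two notions in the plane.
\begin{enumerate}
\item A \emph{cone with $m$ rays} is a measure $\cC=\sum_{i=1}^m\Ha^1|_{\R_+\tau_i}$, where the $\tau_i$ are unit vectors, not necessarily distinct, with $\sum_i\tau_i=0$. Tangent cones of integral $1$-varifolds with $H\in L^2$ have this form.
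\item A point $X$ is a \emph{junction} of $E$ if $(E-X)/r$ converges in $L^1_{loc}$, as $r\to0$, to a finite union of sectors other than $\emptyset$ and $\R^2$. Group the boundary rays of this union into pairs, and take the largest angle between the lines spanned by two paired rays. The \emph{defect} $\df_E(X)$ is the minimum of this angle over all pairings.
\end{enumerate}
The defect vanishes at smooth points and where smooth curves cross. At a corner where $\partial E$ turns by $\theta\le\pi/2$, it equals $\theta$.

\begin{maintheorem}
Let $\gamma=1/64$. The following hold, with $n=2$ in (1)--(3).
\begin{enumerate}
\item For every $m$ there are $s_m,C_m>0$ with the following property. Let $\mu$ be the limit of $\mu_\eps$ along a sequence of bounded energy, and let $\cC$ be a tangent cone of $\mu$ with $m$ rays. If all rays make an angle of at most $s\le s_m$ with a fixed line, then they can be grouped into pairs which are opposite up to an angle $C_ms^{1+\gamma}$.
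\item If $\E^-(E)<\infty$ and $\Omega'\cc\Omega$, then the sum over the junctions of $E$ in $\Omega'$ satisfies
\[
\sum_{X}\df_E(X)^{\frac1{1+\gamma}}<\infty.
\]
\item There is an open set $E\cc\Omega$ whose boundary, with multiplicity one, is an integral varifold with bounded curvature, and
\[
\V(E)<\infty,\qquad \E^-(E)=\infty .
\]
There is also a set $E_1$ whose boundary is smooth except at one point, with $\V(E_1)<\E^-(E_1)$.
\item In dimension $n=3$, there are $\Omega$ and a solid of revolution $\hat E\cc\Omega$ with
\[
\E^-(\hat E)=\E^+(\hat E)=\int_{\partial\hat E}1+|H|^2\dd\Ha^2<\infty,
\]
such that $\E_\eps(u_\eps)\to\infty$ for every sequence of axisymmetric phase fields $u_\eps\to u_{\hat E}$.
\end{enumerate}
\end{maintheorem}

The four parts are proved in Theorems \ref{thm cones} and \ref{thm corners} and Examples \ref{ex one}, \ref{ex braid} and \ref{ex three}.

To interpret (1), read the coordinate along the fixed line as time. The rays are then the paths of $m/2$ particles before and after a collision. The condition $\sum\tau_i=0$ amounts to conservation of momentum and energy. Once three particles are involved, it allows the velocities to change by amounts of order $s$. Part (1) says that phase fields can only permute the velocities, up to a smaller error. This is how the Toda lattice scatters \cite{Mo}.

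The link between nearly parallel layers and the Toda lattice is well known. Del Pino, Kowalczyk, Pacard and Wei \cite{DKPW} used it to construct entire solutions, and Wang and Wei \cite{WW} used it to study solutions of finite Morse index. Solutions near generic arrangements of lines are constructed in \cite{KLPW}. For the cosine potential, the equation itself is integrable. Liu and Wei \cite{LW} showed that its multiple-end solutions have exactly opposite ends, which Chodosh and Mantoulidis \cite{CM} applied to limit interfaces. That argument is specific to the cosine.

Here we show that the conserved quantities of the lattice constrain \emph{every} solution of the quartic equation with nearly parallel ends, along its entire length, and that the constraint passes to arbitrary sequences of bounded energy. We use the convex potential of the stress tensor, as in Gui \cite{Gui} and Wang \cite{Wa}, and Flaschka's Lax pair \cite{Fl}. Part (2) also uses Serre's compensated integrability and his determinantal masses \cite{Se1,Se2}. Part (4) uses Karcher's saddle towers \cite{Ka}.

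We do not obtain a formula for the $\Gamma$-limit, and we do not claim that $\gamma$ is optimal. Whether the $\Gamma$-limit equals $\V$ in three dimensions remains open. Part (4) shows that the planar obstruction can disappear there.

Section \ref{sec aux} collects preliminaries. Entire solutions are treated in Section \ref{sec entire} and general sequences in Section \ref{sec cones}. Section \ref{sec appl} contains the applications and Section \ref{sec ex} the counterexamples.

\section{Proofs}

\subsection{Auxiliary Results}\label{sec aux}

Until Example \ref{ex three} we work in the plane, with points $X=(x,y)$. We identify a rectifiable varifold with its mass measure $\mu$, and put $T_\mu=\tau\otimes\tau\,\mu$, where $\tau$ is a unit tangent. Rescaled measures are denoted by $\mu^{X,r}(A)=r^{-1}\mu(X+rA)$. Replacing $u$ by $u(X+r\,\cdot)$ and $\eps$ by $\eps/r$ turns $\mu_\eps$ into $\mu_\eps^{X,r}$ and multiplies the Willmore energy of corresponding sets by $r$. The stress tensor
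\[
T_\eps=\frac1{c_0}\Big[\Big(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big)I-\eps\,\nabla u\otimes\nabla u\Big]
\quad\text{satisfies}\quad \dv T_\eps=\frac1{c_0}f_\eps\nabla u .
\]
For sequences with $\eps_i\to0$ we write $\mu_i,\alpha_i,T_i$. We use two known results.

\begin{lemma}[{\cite[Theorems 4.1 and 5.1, Proposition 4.9]{RS}}]\label{lem RS}
If $\mu_i+\alpha_i$ is locally bounded in $\Omega$, then along a subsequence $u_i\to\chi$ in $L^1_{loc}$, $\mu_i\to\mu$ and $T_i\to T_\mu$ weakly. Here $|\chi|=1$ almost everywhere, $|D\chi|\le2\mu$, and $\mu$ is an integral varifold with $\int|H_\mu|^2\dd\mu\le\liminf\alpha_i(\Omega)$.
\end{lemma}

\begin{lemma}[{\cite[Section 2.2]{DW}, \cite[Lemma 3.9]{DLW}, rescaled}]\label{lem clear}
There is $\eta_0>0$ such that $|u(X)|>1/2$ whenever $\eps\le\eta_0r$ and $r^{-1}\mu_\eps(B_r(X))+r\alpha_\eps(B_r(X))\le\eta_0$.
\end{lemma}

We also use the monotonicity formula \cite{Si}. An integral $1$-varifold with $H\in L^2$ has locally bounded density. If it is stationary, then $r^{-1}\mu(B_r(X))$ is non-decreasing in $r$, and it is constant only for cones with vertex $X$. By Allard and Almgren \cite{AA}, a stationary integral $1$-varifold is a locally finite network of segments with constant multiplicities.

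Given a cone $\cC$, let $\cP=\cP(\cC)$ be the convex polygon which has one side of length one with outer normal $\tau_i$ for each $i$. Sides with equal normals are placed end to end, and $\cP$ may be a segment. Writing $\cof T=(\tr T)I-T$, the support function of $\cP$ has Hessian $\cof T_\cC$. If two sides of $\cP$ make the angle $\beta$, their convex hull gives the area bound
\begin{equation}\label{eq area}
|\cP|\ge\tfrac12\sin\beta .
\end{equation}
We say that a matrix-valued measure $T$ on $\R^2$ has \emph{blow-down} $\cC$ if $T^{0,R}\to T_\cC$ as $R\to\infty$. The same term is used for a varifold, or for a solution of $\Delta u=W'(u)$, whose tensor has this property.

\begin{lemma}\label{lem potential}
Let $T$ be symmetric, positive semi-definite and divergence free on $\R^2$, with blow-down $\cC$. Then there is a convex function $\Phi$ with $D^2\Phi=\cof T$ whose subgradients all lie in $\cP$. If $|X_i|\to\infty$, $X_i/|X_i|\to\omega$ and $\xi_i\in\partial\Phi(X_i)$, then every limit point of $(\xi_i)$ maximises $\omega\cdot\xi$ over $\cP$.
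\end{lemma}

\begin{proof}
The condition $\dv T=0$ says that $\cof T$ is a Hessian $D^2\Phi$, and $\Phi$ is convex because $T\ge0$. Since $\Delta\Phi$ has mass $O(R)$ in $B_R$, the function $\Phi$ grows at most linearly. Hence $\Phi(R\,\cdot)/R$ converges locally uniformly to the recession function $h$, and $D^2h=\cof T_\cC$. After adding a linear function to $\Phi$, we may assume that $h$ is the support function of $\cP$. All subgradients of $\Phi$ lie in $\partial h(0)=\cP$. The last claim follows from $\xi_i\cdot X_i\ge\Phi(X_i)-\Phi(0)$.
\end{proof}

Call a cone with $m$ rays \emph{$s$-flat} if its rays make angles of at most $s$ with the $x$-axis. We always take $s>0$ small in terms of $m$. The horizontal component of $\sum\tau_i=0$ then forces $m=2k$, with $k$ rays on each side. We write them as $\pm(\cos\theta_j^\pm,\sin\theta_j^\pm)$, where
\[
\theta_1^+\le\dots\le\theta_k^+,\qquad \theta_1^-\ge\dots\ge\theta_k^- ,
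\]
and we let $\Theta^\pm$ be the multisets of these inclinations. The distance between two multisets of $k$ real numbers is the largest difference between corresponding entries after sorting both increasingly. It is a metric, and it does not increase when the same elements are added to both multisets.

Place the lowest vertex of $\cP$ at the origin. Going upwards, the right and left boundaries of $\cP$ consist of the steps $(-\sin\theta_j^\pm,\cos\theta_j^\pm)$, $j=1,\dots,k$. So $\cP$ has width at most $ks$ and height between $k-ks^2$ and $k$. By Lemma \ref{lem potential}, along any vertical line the gradient of $\Phi$ runs from the lowest to the highest vertex of $\cP$.

\begin{lemma}\label{lem slopes}
In Lemma \ref{lem potential}, let $\cC$ be $s$-flat and $\delta\ge s^2$. Let $p_0,p_k$ be the abscissae of the lowest and highest vertex of $\cP$. Suppose that, for almost every $x$ and $1\le j<k$, the vector $(p_j(x),r_j(x))$ is a subgradient of $\Phi$ at a point of $\{x\}\times\R$, with $|r_j(x)-j|\le\delta$. Then for $1\le j\le k$,
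\[
\limsup_{x\to\pm\infty}\big|p_{j-1}-p_j-\sin\theta_j^\pm\big|\le C_ks\delta .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem potential}, the limit points of $(p_j,r_j)$ as $x\to+\infty$ lie on the right boundary of $\cP$. This boundary is a graph over the vertical axis with Lipschitz constant $\tan s$, and its $j$-th step ends at height $j+O(s^2)$. The left boundary is treated in the same way.
\end{proof}

\subsection{Entire Solutions with Nearly Parallel Ends}\label{sec entire}

\begin{theorem}\label{thm entire}
Let $u$ solve $\Delta u=W'(u)$ in $\R^2$, and suppose that its blow-down is an $s$-flat cone with $2k\ge2$ rays, where $s$ is small in terms of $k$. Then $u$ changes sign exactly $k$ times on every vertical line, and
\[
\dist(\Theta^+,\Theta^-)\le C_k\,s^{1+\gamma}.
\]
\end{theorem}

\begin{proof}
All constants depend only on $k$. Put $\delta=s^{1/32}$.

\medskip\noindent\emph{Step 1. A change of variable.}
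Since $g=(|u|-1)_+$ satisfies $\Delta g\ge g^3$ in $\R^2$, it vanishes \cite{Br}. As $u$ is not constant, $|u|<1$. With $q(t)=\tanh(t/\sqrt2)$, write
\[
u=q(z),\qquad w=q'(z)=\frac{1-u^2}{\sqrt2},\qquad D=1-|\nabla z|^2 .
\]
Modica's inequality $|\nabla u|^2\le2W(u)$ \cite{Md} gives $0\le D\le1$. Note that $w$ is comparable to $e^{-\sqrt2|z|}$, that $|\nabla\log w|\le\sqrt2$, and that $\int_\R q'^2=c_0$. The equation becomes $\Delta z=-\sqrt2\,uD$. Define
\[
\cL g=\Delta g-2\sqrt2\,u\,\nabla z\cdot\nabla g=w^{-2}\dv(w^2\nabla g).
\]
Differentiating the equation yields
\begin{equation}\label{eq lin}
\cL z_x=-\sqrt2\,wD\,z_x,\qquad \cL z_y=-\sqrt2\,wD\,z_y .
\end{equation}
The stress tensor is positive semi-definite, and its potential from Lemma \ref{lem potential} satisfies
\begin{equation}\label{eq Hess}
c_0\,D^2\Phi=w^2\big(\nabla z\otimes\nabla z+\tfrac12D\,I\big).
\end{equation}
The integral of $\Phi_{xx}\ge0$ over a horizontal line is at most the width of $\cP$, hence at most $ks$. Moreover $\Phi_{xx}$ is uniformly Lipschitz, since it is a polynomial in $u$ and $\nabla u$. Therefore
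\begin{equation}\label{eq small}
w^2(z_x^2+D)\le C\sqrt s,\qquad wD\le Cs^{1/4}\qquad\text{in }\R^2 .
\end{equation}
Set $\sigma=\sup|z_x|\le1$. The coefficients in \eqref{eq lin} are bounded. Interior estimates for $z_x$, and for $z_x$ minus its mean over $B_1(X)$, give
\begin{equation}\label{eq interior}
|\nabla z_x|\le C\sigma,\qquad |\nabla z_x(X)|\le C\|\nabla z_x\|_{L^2(B_1(X))}+C\sigma s^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 2. A maximum principle.}
For a function of $z$ we have $\cL g(z)=g''(1-D)-\sqrt2\,u\,g'(2-D)$. Let $w_0=1/(2\sqrt2)$, so that $\{w<w_0\}=\{u^2>1/2\}$. On this set,
\begin{equation}\label{eq barriers}
\cL|z|\le-1,\qquad \cL w=w\big[(3u^2-1)(1-D)+2u^2(2-D)\big]\ge w .
\end{equation}
Thus $\sqrt{1+|X|^2}+6|z|$ is a strict supersolution there, and it tends to infinity with $|X|$. Subtracting small multiples of it proves the following. If $U\subset\{w<w_0\}$ is open, $g$ is bounded above, $\cL g\ge0$ in $U$ and $g\le0$ on $\partial U$, then $g\le0$ in $U$.

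Let $M=\sup_{\{w\ge w_0\}}|z_x|$. We apply the principle to $\pm z_x-M-\sqrt2\,\sigma(w_0-w)$ and obtain $\sigma\le M+\sigma/2$. With \eqref{eq small},
\begin{equation}\label{eq sigma}
\sigma\le2M\le Cs^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 3. Vertical lines.}
By \eqref{eq Hess}, $c_0\Phi_{yy}=\frac12w^2(1+z_y^2-z_x^2)\ge\frac14w^2$. Hence
\begin{equation}\label{eq column}
\int_\R w^2\dd y\le C\qquad\text{for every }x,
\end{equation}
and $|z|\to\infty$ as $y\to\pm\infty$. On $\{w\ge w_0\}$ we have $z_y^2\ge1/2$ by \eqref{eq small}. So a point with $|z_y|\le1/2$ lies in $\{u^2>1/2\}$, and at such a point
\[
|z|_{yy}\le-\sqrt2\,|u|D+|z_{xx}|\le-\big(\tfrac34-\sigma^2\big)+C\sigma\le-\tfrac12 .
\]
It follows that the zeros of $z(x,\cdot)$ are simple, and that all its critical points are non-degenerate local maxima of $|z|$. There is at least one zero. There is exactly one critical point between consecutive zeros, and there are no others. The set $\{|z_y|\le1/2\}$ consists of intervals of length at most $2$ around the critical points.

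The zeros are uniformly separated, so by \eqref{eq column} their number $N$ is at most $C$. By the implicit function theorem they form graphs $n_1<\dots<n_N$ over the whole $x$-axis, with slopes at most $2\sigma$. The critical points form smooth graphs $y_j\in(n_j,n_{j+1})$. Put $y_0=-\infty$, $y_N=+\infty$ and $I_j(x)=(y_{j-1}(x),y_j(x))$. Let $\iota_j=\pm1$ be the sign of $z_y$ on $I_j$. These signs alternate.

For $1\le j<N$, define
\[
(p_j,r_j)=\nabla\Phi(x,y_j),\qquad Z_j=|z(x,y_j)|,\qquad a_j=\frac{w(x,y_j)^2}{2c_0}.
\]
Let $(p_0,r_0)$ and $(p_N,r_N)$ be the lowest and highest vertex of $\cP$, and put $a_0=a_N=0$. The role of the velocity of the $j$-th layer is played by
\begin{equation}\label{eq v}
v_j=p_{j-1}-p_j=-\frac1{c_0}\int_{I_j}w^2z_xz_y\dd y,\qquad |v_j|\le ks .
\end{equation}
On the graph of $y_j$ we have $z_y=0$, and hence $\Phi_{xy}=0$. This gives the exact identity
\begin{equation}\label{eq force}
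p_j'=\Phi_{xx}(x,y_j)=a_j\big(1+z_x(x,y_j)^2\big).
\end{equation}
In particular $\int_\R a_j\dd x\le ks$, and the limits $v_j(\pm\infty)$ exist.

\medskip\noindent\emph{Step 4. Inside a layer.}
Let $\eta=\eta(x)$ be a cut-off function at scale $R=s^{-1/8}$, centred anywhere. Multiply the first equation in \eqref{eq lin} by $w^2z_x\eta^2$ and integrate by parts, which is justified by \eqref{eq column}. With \eqref{eq small} we find
\[
\int w^2|\nabla z_x|^2\eta^2\le C\int w^2z_x^2\big(\eta'^2+wD\,\eta^2\big)\le C\sigma^2\big(R^{-1}+Rs^{1/4}\big)\le C\sigma^2\delta^4 .
\]
By \eqref{eq interior}, it follows that $w|\nabla z_x|\le C\sigma\delta^2$ everywhere.

On $I_j\cap\{w\ge\delta\}$, \eqref{eq small} gives $D+z_x^2\le C\delta$, and so $z_y=\iota_j+O(\delta)$. In particular, $z$ takes all values in $\{q'\ge\delta\}$ on this set. Since $\int_{\{q'\ge\delta\}}\dd t/q'\le C/\delta$, the oscillation of $z_x$ on the set is $O(\sigma\delta)$. Now use $z$ as the variable of integration in \eqref{eq v}. As $\int_{\{q'<\delta\}}q'^2=O(\delta^2)$, we get $v_j=-\iota_jz_x(x,n_j)+O(\sigma\delta)$.

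Consequently $M\le ks+C\sigma\delta$, and \eqref{eq sigma} improves to $\sigma\le Cs$. We have shown that
\begin{equation}\label{eq layer}
z_x=-\iota_jv_j+O(s\delta),\qquad z_y=\iota_j+O(\delta)\qquad\text{on }I_j\cap\{w\ge\delta\}.
\end{equation}

On the same set, $c_0\Phi_{yy}=w^2|z_y|(1+O(\delta))$. The rest of $I_j$ contributes $O(\delta^2)$ to $\int w^2\dd y$, because $|z_y|\ge1/2$ outside a set of bounded length. Thus $r_j-r_{j-1}=1+O(\delta)$. Comparing with the height of $\cP$ gives $N=k$, which is the first assertion. Lemma \ref{lem slopes} gives
\begin{equation}\label{eq limits}
v_j(\pm\infty)=\sin\theta_j^\pm+O(s\delta).
\end{equation}

Since $z_y=0$ on the graph of $y_j$, we have $Z_j'=|z|_x$ there, and
\begin{equation}\label{eq loga}
(\log a_j)'=-2\sqrt2\,|u(x,y_j)|\,Z_j'=O(s).
\end{equation}
Hence $a_j\to0$ as $x\to\pm\infty$, and $a_j\le\int|a_j'|\le Cs^2$. This implies $1-|u(x,y_j)|\le Cs$. With $A=\sum_ja_j$, identity \eqref{eq force} yields
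\begin{equation}\label{eq toda1}
v_j'=a_{j-1}-a_j+O(s^2A),\qquad \int_\R A\dd x\le Cs .
\end{equation}

\medskip\noindent\emph{Step 5. Between two layers.}
We claim that for $1\le j<k$,
\begin{equation}\label{eq toda2}
(\log a_j)'=-\sqrt2\,(v_{j+1}-v_j)+\rho_j,\qquad\text{where}\quad\int_\R a_j|\rho_j|\dd x\le Cs^2\delta .
\end{equation}
Replacing $u$ by $-u$ if necessary, assume that $z>0$ between $n_j$ and $n_{j+1}$. Then $\iota_j=1$ and $\iota_{j+1}=-1$. Fix $x_0$. On $U=\{n_j<y<n_{j+1},\ w<\delta\}$, consider
\[
g=z_x+\frac{v_{j+1}(x_0)+v_j(x_0)}2\,z_y-\frac{v_{j+1}(x_0)-v_j(x_0)}2 .
\]
By \eqref{eq lin}, $|\cL g|\le C_1sw$. By \eqref{eq layer},
\[
g=\begin{cases}v_j(x_0)-v_j(x)+O(s\delta)&\text{on the lower boundary of }U,\\
v_{j+1}(x)-v_{j+1}(x_0)+O(s\delta)&\text{on the upper boundary of }U.\end{cases}
\]
Let $R=(1+Z_j(x_0))/\delta$ and $J(x_0)=\int_{|x-x_0|\le R}A\dd x$. Use \eqref{eq toda1} for $|x-x_0|\le R$ and \eqref{eq v} for $|x-x_0|>R$. This gives
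\[
|g|\le Cs\delta+CJ(x_0)+2ks\,\frac{|x-x_0|}R\qquad\text{on }\partial U.
\]
Since $\cL\sqrt{1+(x-x_0)^2}\le1+2\sqrt2\,\sigma\le2$, the maximum principle and \eqref{eq barriers} show that
\[
|g|\le Cs\delta+CJ(x_0)+C_1s(\delta-w)+\frac{2ks}R\Big(\sqrt{1+(x-x_0)^2}+2z\Big)\qquad\text{in }U.
\]
Evaluate this at $(x_0,y_j(x_0))\in U$, where $g=Z_j'-\frac12(v_{j+1}-v_j)$. By the choice of $R$ and \eqref{eq loga}, we obtain $|\rho_j(x_0)|\le Cs\delta+CJ(x_0)$.

It remains to integrate. The bounds $a_j\le Cs^2$ and $a_j\le Ce^{-2\sqrt2Z_j}$ give $a_j\le Cs^{3/2}e^{-Z_j/2}$. If $x$ lies in the interval defining $J(x_0)$, then $Z_j(x_0)\ge\delta|x-x_0|-1$. By Fubini's theorem,
\[
\int a_jJ\dd x_0\le Cs^{3/2}\int A(x)\int e^{-\delta|x-x_0|/2}\dd x_0\dd x\le\frac{Cs^{5/2}}\delta\le Cs^2\delta .
\]
Together with $\int a_j\le ks$, this proves \eqref{eq toda2}.

\medskip\noindent\emph{Step 6. The Lax pair.}
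Let $b_j=(a_j/\sqrt2)^{1/2}$. Let $L(x)$ be the symmetric tridiagonal $k\times k$ matrix with $L_{jj}=v_j$ and $L_{j,j+1}=b_j$. Let $Q(x)$ be the skew-symmetric tridiagonal matrix with $Q_{j,j+1}=-b_j/\sqrt2$. The commutator $[Q,L]$ is symmetric and tridiagonal, with
\[
[Q,L]_{jj}=a_{j-1}-a_j,\qquad [Q,L]_{j,j+1}=-\tfrac1{\sqrt2}(v_{j+1}-v_j)\,b_j .
\]
So \eqref{eq toda1} and \eqref{eq toda2} say that $L'=[Q,L]+\Xi$, where $\Xi$ is symmetric and tridiagonal, with
\[
\Xi_{jj}=O(s^2A),\qquad \Xi_{j,j+1}=\tfrac12b_j\rho_j .
\]
For a smooth function $\varphi$, it follows that $(\tr\varphi(L))'=\tr(\varphi'(L)\,\Xi)$.

Let $P_j$ be the projection onto the first $j$ coordinates. Computing in an eigenbasis of $L$, we get for the Hilbert--Schmidt norm
\[
|\varphi'(L)_{j,j+1}|\le\|[\varphi'(L),P_j]\|\le\|\varphi''\|_\infty\|[L,P_j]\|=\sqrt2\,\|\varphi''\|_\infty\,b_j .
\]
We integrate over $\R$. Since $L(\pm\infty)$ is diagonal,
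\begin{equation}\label{eq conserved}
\Big|\sum_j\varphi(v_j(+\infty))-\sum_j\varphi(v_j(-\infty))\Big|\le Cs^3\|\varphi'\|_\infty+Cs^2\delta\,\|\varphi''\|_\infty .
\end{equation}

Let $\varphi$ increase from $0$ to $1$ on an interval of length $\lambda=Ks\sqrt\delta$, with $|\varphi'|\le C/\lambda$ and $|\varphi''|\le C/\lambda^2$. For a large constant $K$, the right hand side of \eqref{eq conserved} is less than one. If the two multisets $\{v_j(\pm\infty)\}$ were more than $\lambda$ apart, we could place the interval between two corresponding sorted entries, and the left hand side would be at least one. So their distance is at most $Ks\sqrt\delta=Ks^{1+\gamma}$. The theorem follows from \eqref{eq limits}.
\end{proof}

\subsection{Tangent Cones of Limit Varifolds}\label{sec cones}

\begin{definition}
A pair $(\mu,\chi)$ on $\R^2$ is \emph{attainable} if there are $\eps_i\to0$, $R_i\to\infty$ and $u_i\in W^{2,2}(B_{R_i})$ such that $\mu_i\to\mu$ weakly as Radon measures, $u_i\to\chi$ in $L^1_{loc}$, and $\alpha_i(B_R)\to0$ for every $R$.
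\end{definition}

By Lemma \ref{lem RS}, such a $\mu$ is a stationary integral varifold. The class of attainable pairs is invariant under similarities, and it is closed under limits by a diagonal argument. Blowing up at scale $r$ multiplies the Willmore energy by $r$. Hence \emph{every blow-up limit of a pair $(\mu,\chi)$ from Lemma \ref{lem RS} is attainable}.

An attainable cone need not come from a single entire solution, because it may conceal structure on many scales. The next lemma finds the largest of these scales.

\begin{lemma}\label{lem descent}
Let $(\cC,\chi)$ be attainable, where $\cC$ is a cone with $m>0$ rays. Then at least one of the following holds.
\begin{enumerate}
\item There is an entire solution $U$ of $\Delta U=W'(U)$ with blow-down $\cC$.
\item There is an attainable pair $(\cN,\chi_\cN)$ such that $\cN$ has blow-down $\cC$ and all tangent cones of $\cN$ have fewer than $m$ rays.
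\end{enumerate}
If $\cC$ is a multiple of the $x$-axis, then $U$, respectively $\chi_\cN$, has the sign of $\chi$ at $(0,y)$ for all large $|y|$.
\end{lemma}

\begin{proof}
Let $\omega_l$ be the distinct directions of $\cC$, with multiplicities $m_l$. Fix $\beta\le1/2$ such that the angles between them exceed $6\beta$. Let $d(\mu,\nu)$ be the supremum of $|\int\varphi\dd(\mu-\nu)|$ over $1$-Lipschitz functions $\varphi$ vanishing outside $B_2$. By compactness, we can choose $0<\delta_0\le\eta_0\beta^2/32$ with this property: a cone $\cC'$ with $d(\cC',\cC)\le\delta_0$ has exactly $m_l$ rays within the angle $\beta$ of each $\omega_l$, and no other rays.

\medskip\noindent\emph{Choice of the scale.}
Let $Y$ be the normal line through the origin if $\cC$ is a multiple of a line, and $Y=\R^2$ otherwise. Let $u_i$ be a sequence attaining $(\cC,\chi)$. Define $r_i$ as the infimum of those $r\in[\eps_i,1]$ for which some $X\in Y\cap\overline{B_1}$ satisfies
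\begin{equation}\label{eq close}
d(\mu_i^{X,t},\cC)\le\delta_0\qquad\text{for all }t\in[r,1].
\end{equation}
Taking $X=0$ shows that $r_i\to0$. Choose $X_i$ and $\ell_i\in[r_i,2r_i]$ such that \eqref{eq close} holds with $X=X_i$ and $r=\ell_i$. At any limit point of $(X_i)$, the tangent cone of $\cC$ has $m$ rays. By the choice of $Y$, this forces $X_i\to0$. From now on we use coordinates centred at $X_i$. Note that $\mu_i(B_t)\le Ct$ for $t\in[\ell_i,1]$.

\medskip\noindent\emph{The gaps between the rays.}
Let $|X|=t\in[\ell_i,1]$, and let $X$ make an angle of at least $\beta$ with every $\omega_l$. Testing \eqref{eq close} with $(\beta/2-|\cdot-X/t|)_+$ gives $\mu_i(B_{\beta t/4}(X))\le4\delta_0t/\beta$. By Lemma \ref{lem clear}, there is $K$ such that, for large $i$,
\begin{equation}\label{eq gap}
|u_i|>\tfrac12\quad\text{at all such points with }K\ell_i\le|X|\le1 .
\end{equation}
Let $\eta$ be a cut-off function at scale $t$, supported in $B_t$ and in a component of this region on which, say, $u_i>1/2$. There $(u-1)W'(u)\ge W(u)\ge\frac12(u-1)^2$. Testing the definition of $f_{\eps_i}$ with $(u_i-1)\eta^2$ yields
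\begin{equation}\label{eq decay}
\int\eta^2\dd\mu_i\le C\eps_i^2\,\alpha_i(B_t)+C\frac{\eps_i^2}{t^2}\,\mu_i(B_t)\le C\frac{\eps_i^2}t .
\end{equation}

\medskip\noindent\emph{Intermediate scales.}
We claim that
\begin{equation}\label{eq neck}
\mu_i^{X_i,t_i}\to\cC\qquad\text{whenever }t_i\le1\text{ and }t_i/\ell_i\to\infty .
\end{equation}
We may assume that $t_i\to0$. Any subsequential limit is a stationary integral varifold, and all its dilations are $\delta_0$-close to $\cC$. Its tangent cones at zero and at infinity therefore have $m$ rays. By monotonicity, it is itself a cone $\cC'$.

Let $\phi$ be a function of $X/|X|$ which equals one within the angle $2\beta$ of $\omega_l$ and vanishes beyond $3\beta$. Let $\psi_t(X)=\psi(|X|/t)$, where $\psi=1$ on $[0,1/4]$ and $\psi=0$ on $[1/2,\infty)$. Then
\[
\int\phi\,T_i\nabla\psi_1-\int\phi\,T_i\nabla\psi_{t_i}=-\int(\psi_1-\psi_{t_i})\big(\phi\dv T_i+T_i\nabla\phi\big).
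\]
The first term on the right is bounded by $C(\alpha_i(B_1)\mu_i(B_1))^{1/2}$, which tends to zero. Summing \eqref{eq decay} over dyadic annuli bounds the second by $C(\eps_i/t_i)^2$, which also tends to zero. In the limit we find that the $m_l$ unit directions of $\cC'$ near $\omega_l$ add up to $m_l\omega_l$. They are thus all equal to $\omega_l$. This proves \eqref{eq neck}.

\medskip\noindent\emph{The limit at scale $\ell_i$.}
Suppose that $\ell_i/\eps_i$ is bounded along a subsequence. The functions $u_i(\eps_i\,\cdot)$ have locally bounded energy, and they solve the Allen--Cahn equation up to an error tending to zero in $L^2_{loc}$. They are therefore bounded in $W^{2,2}_{loc}$. A subsequence converges locally uniformly and in $W^{1,2}_{loc}$ to an entire solution $U$. By \eqref{eq neck}, a diagonal argument and Lemma \ref{lem RS}, the blow-down of $U$ is $\cC$.

Otherwise $\ell_i/\eps_i\to\infty$. A subsequence of $u_i(\ell_i\,\cdot)$ then attains a pair $(\cN,\chi_\cN)$, and $\cN$ has blow-down $\cC$ for the same reason. By monotonicity, the tangent cones of $\cN$ have at most $m$ rays. If one has $m$ rays, then $\cN$ is the translate of $\cC$ by some $X\in Y$. Put $X_i'=X_i+\ell_iX$, in the original coordinates. Then $\mu_i^{X_i',t_i}\to\cC$ for every choice of $t_i\in[\ell_i/4,1]$. This follows from the convergence to $\cN$ when $t_i/\ell_i$ is bounded, and from \eqref{eq neck} when $t_i/\ell_i\to\infty$. So for large $i$, \eqref{eq close} holds at $X_i'$ with $r=\ell_i/4\in[\eps_i,r_i)$, a contradiction.

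Finally, by \eqref{eq gap} the sign of $u_i$ is constant on each gap between the scales $K\ell_i$ and $1$. This gives the statement on signs.
\end{proof}

\begin{theorem}\label{thm cones}
Let $(\cC,\chi)$ be attainable, where $\cC$ is a cone with $m$ rays.
\begin{enumerate}
\item If $\cC$ is $s$-flat with $s\le s_m$, then $\dist(\Theta^+,\Theta^-)\le C_ms^{1+\gamma}$.
\item The function $\chi$ changes sign precisely across the rays of odd multiplicity.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We use induction on $m=2k$. The case $k=1$ is trivial, and the first alternative of Lemma \ref{lem descent} is covered by Theorem \ref{thm entire}. In the second alternative, $\cN$ is a locally finite network. Let $\Phi$ be the potential of $T_\cN$.

Across an edge with multiplicity $\nu$ and inclination $\theta$, the gradient of $\Phi$ jumps by $\nu(-\sin\theta,\cos\theta)$. Since $\nabla\Phi$ stays in $\cP$, every edge satisfies $|\sin\theta|\le ks$. If the line $\{x\}\times\R$ contains no vertex, let $\Theta(x)$ be the multiset of inclinations of the edges it meets. The cosines of these add up to the height of $\cP$, so $\Theta(x)$ has $k$ elements. Lemma \ref{lem slopes}, with $\delta=Cs^2$, gives
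\[
\limsup_{x\to\pm\infty}\dist(\Theta(x),\Theta^\pm)\le Cs^3 .
\]
Every strip $\{|x|\le R\}$ contains a finite length of $\cN$. By the lower density bound, this part of $\cN$ is bounded, so it has finitely many vertices.

The tangent cone at a vertex $X$ is attainable and has fewer than $m$ rays. Let $s_X\le Cs$ be the largest difference between its inclinations. We apply the induction hypothesis after a rotation. It shows that passing $X$ changes $\Theta(x)$ by at most $Cs_X^{1+\gamma}$. The polygon of this tangent cone is a translate of $\partial\Phi(X)$. The sets $\partial\Phi(X)$ lie in $\cP$ and have disjoint interiors. By \eqref{eq area},
\[
\sum_Xs_X\le C\sum_X|\partial\Phi(X)|\le C|\cP|\le Cs .
\]
Hence $\dist(\Theta^+,\Theta^-)\le Cs^3+C\sum_Xs_X^{1+\gamma}\le Cs^{1+\gamma}$.

(2) After blowing up at a point of a ray, we may assume that $\cC$ is $k$ times the $x$-axis. We again use induction and Lemma \ref{lem descent}. In the first alternative, $U$ changes sign $k$ times on the $y$-axis, by Theorem \ref{thm entire}. In the second, $\cP$ is a vertical segment, so the potential of $T_\cN$ depends only on $y$. Then $\cN$ consists of horizontal lines whose multiplicities are smaller than $k$ and add up to $k$. This cannot happen for $k=1$, and for $k>1$ the induction hypothesis applies to each line. In both alternatives the signs at the two ends of the $y$-axis differ by the factor $(-1)^k$, and the same is then true for $\chi$.
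\end{proof}

Tangent cones of limits with bounded energy are attainable, so part (1) of the Main Theorem follows.

\section{Applications}\label{sec appl}

\subsection{Limits of Solutions of the Allen--Cahn Equation}

Hutchinson and Tonegawa \cite{HT} showed that solutions of $f_\eps=0$ with bounded energy converge to stationary integral varifolds, with odd multiplicity on the phase boundary and even multiplicity elsewhere. These conditions are not sufficient.

For $0<s<1/3$, define angles $\vartheta_i(s)\in(-\pi/2,\pi/2)$ by
\begin{equation}\label{eq junction}
(\sin\vartheta_1,\sin\vartheta_2,\sin\vartheta_3)=(-3s,\,s,\,2s).
\end{equation}
The six directions $(\pm\cos\vartheta_i,\sin\vartheta_i)$ are distinct and add up to zero. They form a cone $\cC_s$, which is the boundary of the union of three alternate sectors.

\begin{corollary}\label{cor HT}
For small $s$, the cone $\cC_s$ is not a tangent cone of any limit of phase fields with bounded energy. In particular, it is not the limit of solutions of the Allen--Cahn equation in any neighbourhood of the origin.
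\end{corollary}

\begin{proof}
The cone is $4s$-flat, with $\Theta^+=\{\vartheta_i\}$ and $\Theta^-=\{-\vartheta_i\}$. The middle entries of these multisets differ by at least $2s$, which exceeds $C_6(4s)^{1+\gamma}$ for small $s$.
\end{proof}

\subsection{Corners of Sets with Finite $\Gamma$-Limit}

A limit varifold may contain curves of even multiplicity which are invisible in $E$, and these can change its tangent cones. We show that they cannot remove the obstruction.

\begin{theorem}\label{thm corners}
Let $\E^-(E)<\infty$ and $\Omega'\cc\Omega$. Then $\sum_X\df_E(X)^{1/(1+\gamma)}<\infty$, where $X$ runs through the junctions of $E$ in $\Omega'$.
\end{theorem}

\begin{proof}
Let $\mu$ be the limit of $\mu_\eps$ along a sequence $u_\eps\to u_E$ of bounded energy. Its tangent cones at points of $\Omega'$ have at most $m_0$ rays, for some $m_0$. Take finitely many junctions $X_j\in\Omega'$, and radii $r\to0$ along which $\mu^{X_j,r}\to\cC_j$ for each $j$. Let $\cP_j=\cP(\cC_j)$. It suffices to prove
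\begin{equation}\label{eq two}
\df_E(X_j)\le C|\cP_j|^{1+\gamma}\qquad\text{and}\qquad\sum_j|\cP_j|\le C,
\end{equation}
with $C$ independent of the chosen junctions.

Let $s\le\pi/2$ be the largest angle between two lines spanned by rays of $\cC_j$. By \eqref{eq area}, the first inequality follows once $\df_E(X_j)\le Cs^{1+\gamma}$. This is trivial unless $s$ is positive and small. In that case, Theorem \ref{thm cones}(1) matches all rays of $\cC_j$ in pairs whose lines differ by at most $Cs^{1+\gamma}$.

Form a second matching by pairing identical rays, so that one copy of each ray of odd multiplicity is left over. By Theorem \ref{thm cones}(2), the remaining rays are exactly the boundary rays of the blow-up of $E$. The union of the two matchings consists of cycles and of paths joining the remaining rays in pairs. The lines at the two ends of a path differ by at most $m_0Cs^{1+\gamma}$. This proves the first inequality.

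For the second we use Serre's inequality \cite{Se1}: a smooth, compactly supported, positive semi-definite symmetric matrix field $S$ on $\R^2$ satisfies
\[
\int\det S\le C\Big(\int|\dv S|\Big)^2 .
\]
Let $0\le\varphi\in C_c^\infty(\Omega)$ equal one near $\overline{\Omega'}$, and let $\eta_r=r^{-2}\eta(\cdot/r)$ be a standard mollifier. Since $H_\mu\in L^2(\mu)$, the divergence of $\varphi T_\mu$ is a finite measure. Hence $S_r=(\varphi T_\mu)*\eta_r$ satisfies $\int\det S_r\le C$ for all $r$.

Let $h_j$ be the support function of $\cP_j$. For fixed $R$, the balls $B_{Rr}(X_j)$ are eventually disjoint, and by scaling
\[
\int_{B_{Rr}(X_j)}\det S_r\ \longrightarrow\ \int_{B_R}\det(T_{\cC_j}*\eta)=\int_{B_R}\det D^2(h_j*\eta).
\]
The smooth convex function $h_j*\eta$ has recession function $h_j$, so the image of its gradient has area $|\cP_j|$. The last integral therefore tends to $|\cP_j|$ as $R\to\infty$. This proves \eqref{eq two}.
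\end{proof}

\section{Counterexamples}\label{sec ex}

The planar sets below can be translated and dilated to fit into any given $\Omega$.

\begin{example}[One junction]\label{ex one}
Fix $s$ as in Corollary \ref{cor HT}. Join the three right rays of $\cC_s$ to the three left rays by nested smooth arcs. This gives three Jordan curves which meet only at the origin and coincide with $\cC_s$ near it. Let $E_1\cc\Omega$ be the set of points enclosed by an odd number of them. The conormals at the origin cancel. Hence $\partial E_1$ is an integral varifold with bounded curvature $\kappa$, and
\[
\V(E_1)\le e\coloneqq\int_{\partial E_1}1+\kappa^2\dd\Ha^1 .
\]
Suppose that $\E^-(E_1)\le e$. Lemma \ref{lem RS} then gives an integral varifold $\mu\ge\Ha^1|_{\partial E_1}$ with $\int1+|H_\mu|^2\dd\mu\le e$. The curvatures of two integral $1$-varifolds with locally bounded first variation agree almost everywhere on their intersection \cite{LM}. Therefore $\mu=\Ha^1|_{\partial E_1}$, which contradicts Corollary \ref{cor HT}. Thus $\V(E_1)<\E^-(E_1)$.
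\end{example}

\begin{example}[An infinite gap]\label{ex braid}
Put
\[
s_j=\frac1{10\,j\log^2(j+2)},\qquad x_j=\sum_{l\ge j}s_l,\qquad t_{i,j}=\tan\vartheta_i(s_j),
\]
with $\vartheta_i$ as in \eqref{eq junction}. Fix a smooth function $g\ge0$ on $[0,1]$ with $g(t)=t$ near $0$, $g>0$ on $(0,1/2]$ and $g=0$ near $1$. For $i=1,2,3$ and $x_{j+1}\le x\le x_j$, set
\begin{equation}\label{eq arcs}
F_i(x)=s_j\Big[t_{i,j}\,g\Big(\frac{x_j-x}{s_j}\Big)+t_{i,j+1}\,g\Big(\frac{x-x_{j+1}}{s_j}\Big)\Big].
\end{equation}
Extend $F_i$ evenly, with $F_i(0)=0$. Between consecutive points $x_j$ we have $F_1<F_2<F_3$ and $|F_i''|\le C$. Near $x_j$ we have $F_i=t_{i,j}|x-x_j|$, and we use this formula to continue the graphs a little beyond $\pm x_1$. Close them up by three disjoint, nested smooth arcs. Let $E\cc\Omega$ be the set of points enclosed by an odd number of the three resulting Jordan curves.

Near $(\pm x_j,0)$, the boundary of $E$ is a translate of $\cC_{s_j}$, so the conormals cancel there. The first variation of the part of $\partial E$ outside the portion over $(-x_J,x_J)$ has two boundary terms, located at $(\pm x_J,0)$. They are opposite vectors of length at most $3$, so their contribution vanishes as $J\to\infty$. Hence $\partial E$, with multiplicity one, is an integral varifold of finite length with bounded curvature. In particular $\V(E)<\infty$.

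The six boundary rays at $(x_j,0)$ span lines with inclinations $\pm\arcsin(ls_j)$, $l=1,2,3$. Thus $\df_E(x_j,0)\ge s_j$. Since $\sum_js_j^{1/(1+\gamma)}=\infty$, Theorem \ref{thm corners} gives $\E^-(E)=\infty$.
\end{example}

\begin{example}[Symmetry breaking in three dimensions]\label{ex three}
Translate the set $E$ of Example \ref{ex braid} so that its closure lies in the half-plane $\{r>0\}$, with coordinates $(r,\zeta)$. Rotate it about the $\zeta$-axis to obtain $\hat E$, and take any bounded open $\Omega\subset\R^3$ with $\hat E\cc\Omega$. The mean curvature of the smooth part of $\partial\hat E$ is bounded, so
\[
\hat e\coloneqq\int_{\partial\hat E}1+|H|^2\dd\Ha^2<\infty .
\]

\medskip\noindent\emph{Axisymmetric phase fields.}
For $u=u(r,\zeta)$, the two- and three-dimensional versions of $f_\eps$ differ by $\eps u_r/r$. On a small neighbourhood of $\overline E$, the integral of $\eps^{-1}(\eps u_r/r)^2$ is bounded by a multiple of the diffuse area. So an axisymmetric sequence converging to $u_{\hat E}$ with bounded energy would give a planar sequence converging to $u_E$ with bounded energy. By Example \ref{ex braid}, there is none.

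\medskip\noindent\emph{General phase fields.}
Applying the lower bound of \cite{RS} in disjoint balls in which $\partial\hat E$ is smooth gives $\E^-(\hat E)\ge\hat e$. The functional $\E^+$ is lower semi-continuous, and it is at most $\int1+|H|^2$ at smooth sets \cite{BP}. It therefore suffices to approximate $\hat E$ in $L^1$ by smooth sets whose energies tend to $\hat e$.

First, replace the graphs over $[-x_J,x_J]$ by those of
\[
2x_J\,t_{i,J}\Big[g\Big(\frac{x_J-x}{2x_J}\Big)+g\Big(\frac{x_J+x}{2x_J}\Big)\Big].
\]
Their curvature is at most $Cs_J/x_J\le C$, so the sets and their energies converge as $J\to\infty$. For fixed $J$, the surface of revolution has finitely many singular circles. Near each of them it is the rotation of a cone $\cC_s$ with vertex $(r_0,\zeta_0)$.

The polygon $\cP(\cC_s)$ is a strictly convex equilateral hexagon. Karcher's construction \cite{Ka} (see also \cite{PT}) associates with it a properly embedded minimal surface in $\R^2_\xi\times\R_t$ which is periodic in $t$. Outside a cylinder around the $t$-axis, this surface consists of six graphs over the half-planes of $\cC_s\times\R$. The graph functions converge exponentially to constants, together with all derivatives.

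Scale this surface by a small factor $\lambda$ for which its period divides $2\pi r_0$. Cut off the graph functions between the distances $\sqrt\lambda$ and $2\sqrt\lambda$ from the axis. The result is embedded and agrees with $\cC_s\times\R$ for $|\xi|\ge3\sqrt\lambda$. Uniformly in $\lambda$, its mean curvature is bounded and its second fundamental form satisfies $|\xi|\,|\mathrm{II}|\le C$. Its area in $\{|\xi|\le3\sqrt\lambda,\ 0\le t\le2\pi r_0\}$ is $O(\sqrt\lambda)$. We insert it along the singular circle by the map
\[
(\xi,t)\mapsto\big((r_0+\xi_1)\cos(t/r_0),\ (r_0+\xi_1)\sin(t/r_0),\ \zeta_0+\xi_2\big).
\]
The pulled back metric differs from the flat one by $O(|\xi|)$ and has bounded derivatives. The mean curvature therefore changes by $O(1+|\xi|\,|\mathrm{II}|)=O(1)$.

Doing this at every singular circle gives a smooth, closed, embedded surface, and changes the energy by $O(\sqrt\lambda)$. The region that it bounds is unchanged outside thin tubes around the circles. Letting $\lambda\to0$ and then $J\to\infty$, we conclude that $\E^-(\hat E)=\E^+(\hat E)=\hat e$.
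\end{example}

\end{document}
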